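# Which triangulated spheres are limits of K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Introduction**
**1. Stanley–Reisner K3 surfaces**
**2. Affine models**
**3. Smoothings of Stanley–Reisner K3 surfaces**
**4. Spheres that cannot be smoothed**

## Introduction

A triangulation $K$ of the 2-sphere with $g+1$ vertices determines a union $X_K$ of $2g-2$ coordinate planes in $\mathbf P^g$, its Stanley–Reisner surface. This surface has trivial dualizing sheaf and the Hilbert polynomial of a K3 surface of genus $g$. Each of its singular points can be smoothed [St]. In this article we determine when $X_K$ is a limit of smooth K3 surfaces.

The problem comes from the study of K3 surfaces and canonical curves by degeneration. The general hyperplane sections of the surfaces $X_K$ are planar graph curves in the sense of Bayer and Eisenbud [BE]. Particular unions of planes were smoothed by Ciliberto, Lopez and Miranda [CLM] and by Ciliberto, Miranda and Teicher [CMT]. Altmann and Christophersen [AC] computed the first order deformations and the obstruction spaces for every $K$, and the versal base when all valences are at most six. To our knowledge there was no criterion for arbitrary $K$, and no example of a triangulated 2-sphere whose surface cannot be smoothed.

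Our criterion is Theorem 1.6. The surface $X_K$ is smoothable if and only if one can attach to each *vertex* of $K$ a polarized rational surface with an anticanonical cycle, subject to two conditions along each edge. The self-intersections of the two curves belonging to the edge must add up to $-2$, and their degrees must agree. These are the numerical data of a projective semistable degeneration of K3 surfaces with dual complex $K$.

The theorem is a global counterpart of Looijenga's criterion, by which a cusp is smoothable exactly when the dual cycle is an anticanonical divisor on a rational surface. There necessity is due to Looijenga [Lo], and sufficiency to Gross, Hacking and Keel [GHK1] and to Engel [E].

The proof occupies Sections 2 and 3. It passes through integral affine spheres, whose use for K3 degenerations we take from [GS], [GHK1], [E], [EF] and [AET]. The sufficiency of our condition is what mirror symmetry predicts. Compare the unpublished work of Gross, Hacking, Keel and Siebert on mirrors of K3 degenerations, and [HK]. Our proof of that half follows the method of Alexeev, Engel and Thompson [AET]. The main new points are the necessity of the condition and its consequences.

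These consequences are drawn in Section 4. For every $g\ge 60$ there is a triangulated sphere whose surface cannot be smoothed (Theorem 4.3). In fact the proportion of smoothable triangulations tends to zero exponentially with $g$ (Theorem 4.4). We do not determine the least genus in which smoothability fails.

## 1. Stanley–Reisner K3 surfaces

**Conventions.** We work over $\mathbf C$, and $\Delta$ is a disc which we shrink freely. The letter $K$ denotes a simplicial triangulation of the 2-sphere with $n=g+1$ vertices. It has $3n-6$ edges and $2n-4$ triangles. Its dual graph $K^*$ is trivalent and 3-connected. By Whitney's theorem, the faces of any embedding of $K^*$ in the sphere are discs corresponding to the vertices of $K$.

This section introduces the objects, states the main theorem, and records two known results on degenerations.

**Definition 1.1.** Index the coordinates $x_v$ of $\mathbf P^g$ by the vertices of $K$. The surface $X_K$ is the reduced union of the coordinate planes spanned by the triangles of $K$. It is *smoothable* if its Hilbert point is a limit of Hilbert points of smooth surfaces.

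(1.2) The surface $X_K$ is arithmetically Gorenstein with trivial dualizing sheaf (see [AC]). Hence nearby smooth surfaces are K3 surfaces. Counting monomials gives the Hilbert polynomial $(n-2)m^2+2$.

Away from the coordinate points $X_K$ has normal crossings, and at those points it has degenerate cusps. So if $H$ is the section $\sum x_v=0$, the pair $(X_K,\epsilon H)$ is semi log canonical for small $\epsilon>0$.

**Definition 1.3.** An *anticanonical pair* $(Y,D)$ is a smooth projective rational surface with a cycle $D=D_1+\dots+D_r\in|-K_Y|$ of $r\ge3$ smooth rational curves. Its *charge* is
$$Q(Y,D)=12-\sum_i(D_i^2+3).$$

(1.4) We use the following standard facts ([GHK1], [GHK2]). The charge is the Euler number of $Y\setminus D$. It is nonnegative, and it vanishes exactly when the pair is toric. The Picard number of $Y$ is $Q+r-2$.

A *corner blow-up* is the blow-up of a node of $D$, with the exceptional curve added to the cycle. An *internal blow-up* is the blow-up of a smooth point of $D$, with $D$ replaced by its strict transform. After some corner blow-ups, every pair is obtained from a toric pair by internal blow-ups. Such a presentation is called a *toric model*.

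Finally, every pair deforms to one having no $(-2)$-curve disjoint from $D$.

**Definition 1.5.** A *dual configuration* for $K$ consists of an anticanonical pair $(Y_v,D_v)$ and an ample class $A_v\in\operatorname{Pic}(Y_v)\otimes\mathbf R$ for each vertex $v$. The components $D_{vw}$ of $D_v$ are indexed by the neighbours $w$ of $v$, in their cyclic order. For every edge $vw$ we require
$$D_{vw}^2+D_{wv}^2=-2,\qquad A_v\cdot D_{vw}=A_w\cdot D_{wv}.$$

Ampleness is an open condition and these equations are rational, so one could equally ask for integral classes $A_v$.

**Theorem 1.6.** *The surface $X_K$ is smoothable if and only if $K$ has a dual configuration.*

The proof is completed in (3.4). It uses Kulikov models, which we now recall.

A *Kulikov model* is a proper semistable family $\mathcal Y\to\Delta$ of analytic surfaces with trivial canonical bundle and K3 general fibre. It has *type III* if the central fibre has a triple point. In that case the central fibre is a *type III surface*. This means that its dual complex is a triangulated sphere, each component forms an anticanonical pair with its double curves, and the two self-intersections of each double curve add up to $-2$. We take the components to be smooth and the dual complex to be simplicial, as can be arranged by a base change and the standard resolution.

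A type III surface is *d-semistable* if the line bundle $T^1=\mathcal Ext^1(\Omega^1,\mathcal O)$ on its singular locus is trivial.

**Theorem 1.7** ([Ku], [PP], [Sh], [La]; see also [AET]). *Let $\mathcal X\to\Delta$ be a flat projective family with trivial dualizing sheaf and smooth K3 fibres over $t\ne0$. Let $H$ be a relatively ample effective Cartier divisor such that $(\mathcal X_0,\epsilon H_0)$ is semi log canonical for small $\epsilon>0$. After a finite base change there are a Kulikov model $\mathcal Y$ and a crepant morphism $\mathcal Y\to\mathcal X$ which is an isomorphism over $t\neq0$.*

In the language of [AET], a divisor model exists, and its stable model is $\mathcal X$ by the uniqueness of stable limits.

**Theorem 1.8** ([F], [FS]; see also [AE]). *Let $Y$ be a d-semistable type III surface and $L$ a line bundle on $Y$ with $L^2>0$. Then $Y$ is the central fibre of a Kulikov model to which $L$ extends.*

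## 2. Affine models

Here we translate dual configurations into affine geometry. An affine structure on a surface will always have transition maps in $GL_2(\mathbf Z)\ltimes\mathbf R^2$. Segments of rational direction are measured by their lattice length.

(2.1) Let $u\in\mathbf Z^2$ be primitive, let $t\ge0$, and let $\lambda$ be a primitive integral linear form vanishing on $u$. We change the affine structure of $\mathbf R^2$ along the ray $\{su: s>t\}$ by using there the chart
$$x\longmapsto x+\max(\lambda(x),0)\,u.$$
We call this a *cut*. The resulting singular point $tu$ is a *node* (a focus-focus point), with *invariant line* $\mathbf Ru$. Where $q$ cuts overlap, the added term is multiplied by $q$.

Let $f$ and $h$ be constant integral vector fields on the two sides of the invariant line, pointing away from it, with $\lambda(f)=1$ and $\lambda(h)=-1$. The sum $f+h$ makes sense at each nonsingular point of the line, and the cut adds $u$ to it. Consequently:

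(2.1.1) *If one moves along the invariant line with primitive direction $e=\pm u$, then $f+h$ increases by $e$ on passing the node.*

(2.2) An anticanonical pair $(V,D)$ determines an affine plane with a possible singularity at the origin [GHK1]. Take one unimodular cone $\langle u_i,u_{i+1}\rangle$ for each node of $D$, and glue so that
$$u_{i-1}+u_{i+1}=-D_i^2\,u_i. \tag{2.2.1}$$
For a toric pair this is the plane of its fan. A corner blow-up only subdivides a cone. An internal blow-up on $D_i$ is a cut along $u_i$ with $t=0$.

A toric model therefore presents this plane as $\mathbf R^2$ with several cuts starting at the origin. Let us make them start instead at distinct small values $t>0$. This changes the affine structure only near the origin. The origin becomes nonsingular, with the structure of the toric fan, and the new singularities are nodes. We call this operation *spreading out* the singularity. It is the nodal slide of [Sy].

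**Definition 2.3.** A *nodal polygon* is a closed disc with an affine structure outside finitely many interior nodes. Along its boundary it is locally isomorphic to the first quadrant, and it has at least three corners.

Let a side run from a corner $P$ to a corner $P'$ with primitive direction $e$. Let $f$ and $f'$ be the primitive directions of the other sides issuing from $P$ and $P'$. The *self-intersection* of the side is the integer $a$ such that $f'=f-ae$, the vectors being compared along the side.

**Proposition 2.4.** *Fix $r\ge3$, integers $a_1,\dots,a_r$ and positive real numbers $\ell_1,\dots,\ell_r$. The following are equivalent.*

1. *There is a nodal polygon whose consecutive sides have self-intersections $a_i$ and lengths $\ell_i$.*
2. *There is an anticanonical pair $(Y,D)$ with an ample real class $A$ such that $D_i^2=a_i$ and $A\cdot D_i=\ell_i$.*

*Proof.* By a *symplectic pair* we mean a closed symplectic 4-manifold with a cycle of symplectic spheres, meeting positively and transversally, whose sum is Poincaré dual to $c_1$. We use three known results.

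(i) A nodal polygon is the base of an almost toric fibration. The preimage of its boundary makes the total space a symplectic pair. The self-intersections and areas of the spheres are the self-intersections and lengths of the sides ([Sy], §§5 and 8).

(ii) Every symplectic pair is symplectically deformation equivalent to an anticanonical pair with a Kähler form ([LM1], [LM2]).

(iii) For every anticanonical pair with a Kähler form there is an almost toric fibration over a disc whose boundary cycle has the same self-intersections and areas ([EF], §5; [LMN]).

By (iii), the second condition implies the first.

Conversely, start from a nodal polygon. By (i) and (ii) we get a pair $(Y,D)$ with $D_i^2=a_i$, and a symplectic form $\omega$ on $Y$ which is deformation equivalent to a Kähler form. Its class $A$ satisfies $A\cdot D_i=\ell_i$. By (1.4) we may assume that no $(-2)$-curve is disjoint from $D$. It remains to show that $A$ is ample.

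The class $A$ is joined to a Kähler class through classes of positive square. By the Hodge index theorem it is positive on every irreducible curve of nonnegative self-intersection. By adjunction, any other irreducible curve is a component of $D$ or a $(-1)$-curve. The class of a $(-1)$-curve remains represented by a symplectic sphere when the symplectic form is deformed [M]. So $A$ is positive on all curves, and it is ample by Nakai's criterion for real classes. ∎

**Definition 2.5.** An *affine model* for $K$ is a 2-sphere $B$, with an affine structure outside finitely many nodes, together with an embedded copy $R$ of $K^*$ satisfying two conditions.

- Each vertex of $R$ is a nonsingular point of $B$. In a suitable chart its three edges leave in the directions $(1,0)$, $(0,1)$ and $(-1,-1)$.
- Each edge of $R$ is straight. It may pass through nodes, but only along their invariant lines.

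The model is *clean* if no node lies on $R$.

The closed face $P_v$ corresponding to a vertex $v$ of $K$ is a nodal polygon. Indeed, a node on $R$ causes no singularity in either of the two closed half-planes bounded by its invariant line. We write $a_{vw}$ for the self-intersection of the side of $P_v$ shared with $P_w$.

**Lemma 2.6.** *If the common side of $P_v$ and $P_w$ contains $q_{vw}$ nodes, then $a_{vw}+a_{wv}=q_{vw}-2$.*

*Proof.* Let $e$ be the direction of the side. At its initial point the other two edges have directions $f,h$ with $f+h=-e$. At its final point they have directions $f',h'$ with $f'+h'=e$.

Transport $f$ and $h$ to the final point, each within its own face. By (2.1.1) their sum there is $(q_{vw}-1)e$. Now use $f'=f-a_{vw}e$ and $h'=h-a_{wv}e$. ∎

**Proposition 2.7.** *If $K$ has an affine model, it has a dual configuration. If $K$ has a dual configuration, it has a clean affine model.*

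*Proof.* Given an affine model, apply Proposition 2.4 to each face. We obtain pairs $(Y'_v,D'_v)$ with ample classes $A'_v$. Their degrees agree along the edges of $K$, and their self-intersections are the $a_{vw}$.

Choose distinct real numbers $c_v$. For each edge $vw$ with $c_v<c_w$, blow up $q_{vw}$ general points of $D'_{vw}\subset Y'_v$. Call the resulting pairs $(Y_v,D_v)$. By Lemma 2.6 they satisfy $D_{vw}^2+D_{wv}^2=-2$. Put
$$M_v=\sum_w(c_w-c_v)D_{vw},\qquad A_v=A'_v+\epsilon M_v,$$
where $A'_v$ is pulled back to $Y_v$. The class $M_v$ is positive on each exceptional curve of $Y_v\to Y'_v$. Hence $A_v$ is ample for small $\epsilon>0$.

If $vwu$ and $vwu'$ are the two triangles on the edge $vw$, then
$$M_v\cdot D_{vw}=(c_w-c_v)D_{vw}^2+c_u+c_{u'}-2c_v .$$
It follows that
$$M_v\cdot D_{vw}-M_w\cdot D_{wv}=(c_w-c_v)(D_{vw}^2+D_{wv}^2+2)=0 .$$
So we have a dual configuration.

For the second assertion, Proposition 2.4 turns a dual configuration into nodal polygons $P_v$. Corresponding sides have equal lengths, so the polygons glue to a sphere in which the sides form a copy of $K^*$.

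In the notation of Lemma 2.6, we extend the affine structure across each side by declaring that $f+h=-e$ at its initial point. At its final point we then have
$$f'+h'=-e-(D_{vw}^2+D_{wv}^2)\,e=e .$$
Thus at each vertex of $K^*$ the three corners fit together as the fan of $\mathbf P^2$. This is a clean affine model. ∎

## 3. Smoothings of Stanley–Reisner K3 surfaces

In this section we prove Theorem 1.6. We first extract an affine model from a smoothing, and then build a smoothing from a clean affine model.

**Proposition 3.1.** *If $X_K$ is smoothable, then $K$ has an affine model.*

*Proof.* Let $\mathcal X\subset\mathbf P^g\times\Delta$ be a smoothing. By (1.2) and Theorem 1.7 we may assume that there is a crepant morphism $\pi:\mathcal Y\to\mathcal X$ from a Kulikov model. Let $T$ be the dual complex of $\mathcal Y_0$. For each triangle $\sigma$ of $K$, exactly one component $V_\sigma$ of $\mathcal Y_0$ maps birationally onto the plane of $\sigma$.

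*Step 1 (a copy of $K^*$ in $T$).* Let $\ell$ be the line common to the planes of adjacent triangles $\sigma$ and $\sigma'$. Near a general point of $\ell$, a general hyperplane section of $\mathcal X$ has equation $xy=t^k$ for some $k\ge1$. Its preimage in $\mathcal Y$ is smooth and crepant, so it is the minimal resolution.

The exceptional curves form a chain, which is ordered from $\sigma$ to $\sigma'$. Monodromy along $\ell$ therefore cannot permute them. We obtain distinct components
$$V_\sigma=V_0,\ V_1,\ \dots,\ V_k=V_{\sigma'} .$$
Consecutive ones meet along a curve mapping isomorphically to $\ell$. For $0<j<k$, the map $V_j\to\ell$ is a ruling. Two double curves of $V_j$ are sections of it, and the others lie in fibres.

These components give a path in $T$. Paths belonging to different lines meet only at their ends, because their inner components have different images in $X_K$. The union $R$ of the paths is thus an embedded copy of $K^*$.

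*Step 2 (toric models along $R$).* The double curves of $V_\sigma$ form a reduced anticanonical divisor. Its image in $\mathbf P^2$ is a cubic containing the three coordinate lines, so it is their union. Hence $V_\sigma$ arises from the toric pair $\mathbf P^2$ by corner and internal blow-ups. In particular $\mathcal Y$ has type III.

The two kinds of blow-up commute, so we can do the corner ones first. This gives a toric model of $V_\sigma$ in which the three edges of $R$ are the rays of the fan of $\mathbf P^2$.

Now consider an inner component $V_j$. The two sections divide the rest of its cycle into two chains, which we make nonempty by corner blow-ups. These chains lie over two distinct points $0,\infty$ of $\ell$.

By adjunction, a component of a reducible fibre which is not in the cycle is either a $(-1)$-curve meeting the cycle once or a $(-2)$-curve disjoint from it. Contract curves of the first kind as long as any exist. A reducible fibre must contain a $(-1)$-curve, so the fibres away from $0,\infty$ are now irreducible. The fibres over $0,\infty$ are connected, so they now lie entirely in the cycle.

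The complement of the cycle is then a $\mathbf C^*$-bundle over $\mathbf C^*$, and the pair is toric by (1.4). Every class $M$ on a toric surface satisfies $\sum(M\cdot D_i)u_i=0$. Applied to the fibre class, this shows that the rays of the two sections are opposite. So $V_j$ has a toric model in which the two edges of $R$ form a straight line.

*Step 3 (the affine structure).* Identify each triangle of $T$ with a unimodular lattice triangle, and glue adjacent triangles by (2.2.1). The prescriptions at the two ends of an edge agree, because the self-intersections of a double curve add up to $-2$. Near each vertex of $T$ we obtain the plane (2.2) of the corresponding component.

Spread out all the singularities. At the vertices on $R$ use the toric models of Step 2, and elsewhere use any toric model. The trivalent vertices of $R$ now have the form required by Definition 2.5, and the edges of $R$ are straight. A node lands on $R$ only if the ray of its cut runs along $R$, and then its invariant line does too. So we have an affine model. ∎

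For the converse we need to glue rational surfaces so that all numerical classes become line bundles. The next lemma is a special case of the period calculations of [FS] and [GHK2].

Each boundary curve $C$ of a smooth toric surface has a coordinate character, unique up to inversion. Let $m_C$ be the point where it equals $-1$.

**Lemma 3.2.** *Let $Y$ be a type III surface in which each component is a toric pair, or the blow-up of a toric pair at one of the points $m_C$. Suppose that the gluing of double curves identifies the points $m_C$. Then:*

1. *Line bundles on the components whose degrees agree on the double curves are the restrictions of a line bundle on $Y$.*
2. *The surface $Y$ is d-semistable.*

*Proof.* Let $V$ be a component, with cycle $D_V$. We claim that every line bundle $M$ on $V$ satisfies
$$M|_{D_V}\cong\mathcal O_{D_V}\Big(\sum_C(M\cdot C)\,m_C\Big).$$
An ample line bundle on a toric surface has a section whose coefficients along each side of its polygon are the binomial coefficients. That section restricts to the stated divisor. Ample bundles generate the Picard group, so the claim holds for toric $V$. It also holds for the exceptional curve over a point $m_C$, and hence in general.

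Thus bundles with matching degrees restrict on the cycles $D_V$ to pullbacks of a single line bundle on $\operatorname{Sing}Y$. Since $Y$ is the pushout of $\coprod V$ and $\operatorname{Sing}Y$ along $\coprod D_V$, they patch together. This proves (1).

For (2), let $W$ be the union of the components other than $V$. The curve $D_V$ is a Cartier divisor on both $V$ and $W$, and
$$T^1|_{D_V}=\mathcal O_V(D_V)|_{D_V}\otimes\mathcal O_W(D_V)|_{D_V}.$$
The degrees of $\mathcal O_V(-D_V)$ and $\mathcal O_W(D_V)$ agree on each double curve in $V$. By (1), some line bundle $N$ on $Y$ has the same restriction to every component as these two bundles.

The dual complex of $W$ is a disc, so a line bundle on $W$ is determined by its restrictions to the components. Therefore $N|_W\cong\mathcal O_W(D_V)$, and $T^1$ is trivial on $D_V$. The cycles $D_V$ generate the first homology of $\operatorname{Sing}Y$, so $T^1$ is trivial. ∎

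**Proposition 3.3.** *If $K$ has a clean affine model, then $X_K$ is smoothable.*

*Proof. Step 1 (a lattice triangulation).* Triangulate $B$ by straight triangles, so that $R$ is a subcomplex and each node is a vertex with an edge along its invariant line. Develop each triangle in $\mathbf R^2$.

The edge vectors satisfy homogeneous linear equations with integer coefficients. These equations say that each triangle closes up, that the two copies of an edge correspond under the gluing matrix, and that the edges on $R$ and the chosen invariant edges have their given directions.

A nearby solution has the same gluing matrices, and defines another clean affine model. We take a rational solution and rescale it, so that all the triangles are lattice triangles. Subdividing them using all their lattice points gives a triangulation $T$ by unimodular triangles.

*Step 2 (a Kulikov model).* The star of a nonsingular vertex of $T$ is a complete unimodular fan. To that vertex we assign its toric pair.

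At a node, removing the cut along the chosen invariant edge again gives such a fan. To the node we assign the blow-up of that toric pair at $m_C$, where $C$ is the curve of the invariant edge.

In both cases (2.2.1) holds. So the two self-intersections attached to an edge of $T$ add up to $-2$. Glue the pairs according to $T$, matching the nodes of the cycles and the points $m_C$. We get a type III surface $Y$, which is d-semistable by Lemma 3.2.

The component $V_\sigma$ at a trivalent vertex $\sigma$ of $R$ has a toric birational morphism to $\mathbf P^2$. The component at any other vertex of $T$ on $R$ has a toric ruling over $\mathbf P^1$, because its fan contains the two opposite rays along $R$. Take the pullback of $\mathcal O(1)$ on these components, and the trivial bundle on all the others.

The degree of these bundles on a double curve is $1$ if its edge lies in $R$, and $0$ otherwise. By Lemma 3.2 they glue to a line bundle $L$, with $L^2=2n-4$. By Theorem 1.8, $(Y,L)$ is the central fibre of a Kulikov model $(\mathcal Y,\mathcal L)$.

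*Step 3 (sections).* For a vertex $v$ of $K$, let $Z_v\subset Y$ be the union of the closed strata whose open simplices lie in the interior of $P_v$. This set is connected, and $L$ is trivial on each of its irreducible components. Choose a point $z_v\in Z_v$. A section of $L$ which vanishes at one point of $Z_v$ vanishes on all of it.

If $\sigma=uvw$, the fibres of $V_\sigma\to\mathbf P^2$ over the three coordinate points lie in $Z_u$, $Z_v$ and $Z_w$. For a ruled component between $P_v$ and $P_w$, the two toric fibres lie in $Z_v$ and $Z_w$. Every other component lies in some $Z_v$. It follows that evaluation at the points $z_v$ is an injection
$$H^0(Y,L)\longrightarrow\mathbf C^n. \tag{3.3.1}$$

A section of $L^{-1}$ vanishes on the components along $R$, and then everywhere by connectedness. Semicontinuity and Serre duality give $h^2(\mathcal L_t)=0$. By Riemann–Roch, $h^0(\mathcal L_t)\ge n$.

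Therefore $h^0(\mathcal L_t)=n$ for all small $t$, the map (3.3.1) is an isomorphism, and all sections of $L$ extend. The basis dual to the points $z_v$ has no common zero on $Y$. It maps each $V_\sigma$ birationally onto the coordinate plane of $\sigma$, and the other components into coordinate lines. We obtain a morphism
$$\varphi:\mathcal Y\to\mathbf P^g\times\Delta,\qquad \varphi(Y)=X_K .$$

*Step 4 (the limit of the images).* As in [GP, Remark 3.1], the image $\mathcal X$ of $\varphi$ is flat over $\Delta$. Its central fibre contains $X_K$, so its fibres have degree at least $2n-4=\mathcal L_t^2$. Hence $\varphi_t$ is birational for small $t\ne0$.

By [SD], $\mathcal X_t$ is then a K3 surface with at most rational double points, and its Hilbert polynomial is $(n-2)m^2+2$. This is also the Hilbert polynomial of the subscheme $X_K\subset\mathcal X_0$. So $\mathcal X_0=X_K$.

Finally, a general deformation of $(\mathcal Y_t,\mathcal L_t)$ has Picard number one. Its line bundle is ample and still defines a birational morphism, which is an embedding by [SD]. Thus each $\mathcal X_t$ is a limit of smooth surfaces, and so is $X_K$. ∎

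(3.4) *Proof of Theorem 1.6.* A smoothing gives an affine model by Proposition 3.1, and then a dual configuration by Proposition 2.7. A dual configuration gives a clean affine model by Proposition 2.7, and then a smoothing by Proposition 3.3. ∎

## 4. Spheres that cannot be smoothed

We now apply the criterion. Given a dual configuration, write $Q_v$ for the charge of $(Y_v,D_v)$.

**Lemma 4.1.** *In any dual configuration, $\sum_vQ_v=24$.*

*Proof.* Each edge contributes $(D_{vw}^2+3)+(D_{wv}^2+3)=4$ to the sums in Definition 1.3. The total charge is therefore $12n-4(3n-6)=24$. ∎

A *tripod* in $K$ is a set consisting of a vertex of valence six, its centre, and three of its neighbours of valence three. Two vertices of valence three are adjacent only in the tetrahedron. So these three neighbours occupy alternate positions around the centre.

**Lemma 4.2.** *In any dual configuration, the charges of the four vertices of a tripod add up to at least $2$.*

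*Proof.* Let $v$ be the centre and $p$ one of the other three vertices. If $Q_p=0$, then $Y_p=\mathbf P^2$ and $D_{pv}^2=1$, so $D_{vp}^2=-3$.

Suppose first that all three outer vertices have charge zero. The cycle $D_v$ then consists of three disjoint $(-3)$-curves alternating with three curves $B_1,B_2,B_3$. Let $B_i'$ be $B_i$ plus one third of the sum of its two neighbours. The classes $B'_i$ are orthogonal to the $(-3)$-curves, and
$$3\,B_i'^2=3B_i^2+2,\qquad 3\,B_i'\cdot B_j'=1\quad(i\ne j).$$
The determinant of the matrix $(3B'_i\cdot B'_j)$ is congruent to $1$ modulo $3$. Hence the six components of $D_v$ are linearly independent. The Picard number of $Y_v$ is $Q_v+4$, so $Q_v\ge2$.

The only remaining way to have total charge less than $2$ is that $v$ and two of the outer vertices have charge zero. Then $Y_v$ is toric with six boundary curves, two of which have self-intersection $-3$. Contracting a boundary $(-1)$-curve gives a toric surface with five boundary curves, two of which have self-intersection at most $-2$.

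Such a surface is a corner blow-up of a Hirzebruch surface. Its sequence of self-intersections is therefore $(a,0,-a-1,-1,-1)$ for some integer $a$. At most one of these numbers is less than $-1$, a contradiction. ∎

To *stack* a triangle is to add a vertex inside it, joined to its three vertices. To *stack it twice* is to stack it and then stack the three new triangles. This adds four vertices, which form a tripod. It raises the valence of each vertex of the original triangle by three.

**Theorem 4.3.** *If $K$ contains thirteen pairwise disjoint tripods, then $X_K$ is not smoothable. In particular, for every $g\ge60$ there is a triangulated sphere $K$ such that $X_K\subset\mathbf P^g$ is not a limit of smooth surfaces.*

*Proof.* By Lemma 4.2 a dual configuration would have total charge at least $26$, contrary to Lemma 4.1. So Theorem 1.6 gives the first assertion.

For the second, take any triangulation with $g-51\ge9$ vertices. It has at least fourteen triangles. Stack thirteen of them twice. The result has $g+1$ vertices and thirteen disjoint tripods. ∎

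The next proof is a pattern argument of the kind used by Richmond and Wormald [RW].

**Theorem 4.4.** *Let $u_n$ be the number of isomorphism classes of triangulated spheres with $n$ vertices. Let $b_n$ be the number of those for which $X_K$ is smoothable. There is a constant $c<1$ such that $b_n\le c^nu_n$ for all large $n$.*

*Proof.* A triangulation has at most $12n$ rootings and at most $12n$ automorphisms. Tutte's enumeration of rooted triangulations [T] therefore gives $u_n^{1/n}\to\gamma=256/27$.

Each vertex belongs to at most three tripods. By Theorem 1.6 and Lemmas 4.1 and 4.2, a smoothable $K$ has at most $36$ tripods.

Take such a $K$ with $n>4$, choose $j$ of its triangles, and stack each of them twice. We claim that the result $K'$ has at most $j+36$ tripods.

An old vertex whose valence is unchanged can be a centre in $K'$ only if it was one in $K$. An old vertex whose valence has risen to six had valence three, so its three old neighbours have valence at least four. Only two of its new neighbours have valence three, so it is not a centre. The new vertices supply $j$ centres, which proves the claim.

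The choice of the $j$ inserted tripods in $K'$ recovers $K$. It also recovers the chosen triangles, up to an automorphism of $K$. Hence
$$b_n\binom{2n-4}{j}\le 12n\binom{j+36}{36}\,u_{n+4j}.$$
Take $j=\lfloor\delta n\rfloor$ with $0<\delta<\gamma^{-4}$. Since $\binom{2n-4}{j}\ge\delta^{-j}$, we obtain
$$\limsup b_n^{1/n}\le\gamma\,(\gamma^4\delta)^\delta<\gamma .$$
This proves the theorem. ∎

(4.5) We end with two applications in the positive direction. Suppose that all valences of $K$ are at most six. To a vertex of valence $r$ assign a del Pezzo surface of degree $r$, with an anticanonical cycle of $r$ lines and the anticanonical polarization. This is a dual configuration, so $X_K$ is smoothable.

Next let $K^+$ be obtained from this $K$ by stacking every triangle once. Blow up all the corners of each of the del Pezzo surfaces. Assign the exceptional curves to the old edges, and the strict transforms, which are $(-3)$-curves, to the new edges. For $N$ large, polarize by $N$ times the old polarization minus the exceptional curves. To each new vertex assign $\mathbf P^2$ with $\mathcal O(N-2)$. This is again a dual configuration, so $X_{K^+}$ is smoothable.

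If $K$ has at least nine vertices, stacking every triangle of $K^+$ once more gives a surface which cannot be smoothed, by Theorem 4.3.
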